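\documentclass[11pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=red]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\maxcut}{\operatorname{maxcut}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\Vert #1\right\Vert}
\newcommand{\inner}[1]{\left\langle #1\right\rangle}
\newcommand{\NP}{\textnormal{\textbf{NP}}}
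\newcommand{\RP}{\textnormal{\textbf{RP}}}

\title{A sharp computational phase transition on sparse graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the hard-core model has a sharp computational phase transition on sparse graphs of unbounded maximum degree.
For every $d\ge2$ there is a threshold $\lambda_d=\Theta(1/d)$ such that the partition function of $d$-degenerate graphs has an FPRAS when $\lambda<\lambda_d$, and is \NP{}-hard to approximate when $\lambda>\lambda_d$.
Sharp thresholds also exist for arboricity, maximum average degree, and unions of planar graphs.
In each case the threshold is the point where the susceptibility diverges.
Moreover $\lambda_2<3/4$, so approximately counting independent sets is \NP{}-hard on $2$-degenerate graphs.
We also give an FPRAS at activity $O(1/d)$ for every multi-spin system whose activities cannot be increased by pinning.
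\end{abstract}

\maketitle

\section{Introduction}

Let $G=(V,E)$ be a graph, and let $\cI(G)\subseteq\{0,1\}^V$ consist of the indicator vectors of its independent sets.
The hard-core model with activity $\lambda>0$ is the distribution
\[
  \mu_{G,\lambda}(\sigma):=\frac{\lambda^{|\sigma|}}{Z(G,\lambda)},
  \qquad\text{where}\qquad
  Z(G,\lambda):=\sum_{\sigma\in\cI(G)}\lambda^{|\sigma|}.
\]
On graphs of maximum degree $\Delta$, the complexity of approximating $Z$ changes at a single point, the tree uniqueness threshold $\lambda_c(\Delta)\sim e/\Delta$.
The problem is tractable below this point \cite{Wei06,ALO24} and \NP{}-hard above it \cite{Sly10,SS14,GSV16}.

Much less is known for graphs that are sparse but contain vertices of large degree.
There are algorithms in terms of the adjacency spectrum \cite{Hay06,CCCYZ25} and the connective constant \cite{SSSY17}, and for bipartite graphs with a degree bound on one side \cite{LL15,CLY23}.
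None of these parameters is bounded even on trees.
Recently, Guo and Zhang \cite{GZ26} gave a fully polynomial-time randomised approximation scheme (FPRAS) for all planar graphs when $\lambda<1/1443$, complementing hardness for $\lambda>312$ \cite{GJM15}.
Their motivating question was whether the sparsity of planar graphs leads to a transition like the one for bounded degree.
Their algorithm needs a star colouring with a bounded number of colours, which sparsity does not provide: the $1$-subdivisions of cliques are $2$-degenerate and have no such colouring.
For general graphs of bounded degeneracy, we are not aware of an earlier FPRAS at any constant activity.

We show that sparsity alone produces a computational phase transition, and that the transition is sharp.
Call a nonempty class $\cG$ of graphs \emph{sparse} if its members have bounded average degree.
Call it \emph{extensible} if it is closed under induced subgraphs, disjoint unions, and adding a new vertex with at most two neighbours.
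The following classes have both properties:
\begin{itemize}
  \item $d$-degenerate graphs (every subgraph has a vertex of degree at most $d$), for $d\ge2$;
  \item graphs of arboricity at most $d$ (unions of $d$ forests), for $d\ge2$;
  \item graphs of thickness at most $t$ (unions of $t$ planar graphs), for $t\ge2$;
  \item graphs of maximum average degree at most $\Delta$, for real $\Delta\ge4$.
\end{itemize}
The \emph{susceptibility} of $G$ is the largest eigenvalue of the covariance matrix of $\mu_{G,\lambda}$, namely
\[
  \chi(G,\lambda):=\max_{\norm{a}_2=1}\Var_{\sigma\sim\mu_{G,\lambda}}\inner{a,\sigma}.
\]
Define
\begin{align}\label{eq:threshold}
  \lambda_*(\cG):=\inf\left\{x\,e^{1/\chi(H,x)} \;:\; H\in\cG,\ V(H)\neq\emptyset,\ x>0\right\}.
\end{align}

\begin{theorem}\label{thm:main}
Let $\cG$ be sparse and extensible. Then $0<\lambda_*(\cG)<\infty$, and the following hold for every fixed $\lambda>0$.
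\begin{enumerate}
  \item\label{item:easy} If $\lambda<\lambda_*(\cG)$, then $\sup_{G\in\cG}\chi(G,\lambda)<\infty$, Glauber dynamics mixes in polynomial time on $\cG$, and $Z(\cdot,\lambda)$ has an FPRAS on $\cG$.
  \item\label{item:hard} If $\lambda>\lambda_*(\cG)$, then $\sup_{G\in\cG}\chi(G,\lambda)=\infty$. Moreover, there is $c>0$ such that Glauber dynamics needs $e^{c|V(G)|}$ steps to mix for infinitely many $G\in\cG$, and it is \NP{}-hard to approximate $Z(G,\lambda)$ within a factor $e^{c|V(G)|}$ for $G\in\cG$. In particular, there is no FPRAS unless $\NP=\RP$.
\end{enumerate}
\end{theorem}

Bounded susceptibility is an unnormalised form of spectral independence \cite{ALO24}.
Spectral independence is known to be necessary for Glauber dynamics to have optimal relaxation time \cite{AJKPV24}.
Theorem~\ref{thm:main} says that, on these classes, bounded susceptibility is necessary for \emph{any} efficient algorithm, except possibly at the threshold itself.

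Our second result locates the threshold. Write $\lambda_d$ for the value of $\lambda_*$ on $d$-degenerate graphs.

\begin{theorem}\label{thm:location}
For all integers $d,M\ge2$,
\[
  \frac1{8d}\le\lambda_d\le\frac{p_0}{(1-p_0)^{d+M}},
  \qquad\text{where}\qquad
  p_0:=\frac{1}{\sqrt{dM}+\sqrt{(d-1)(M-1)}}.
\]
The limit of $d\lambda_d$ as $d\to\infty$ exists, and it lies between $1/8$ and $\frac12(\sqrt2-1)e^{\sqrt2}<0.852$.
\end{theorem}

One might expect the bounded degree theory to survive with $\Delta$ replaced by the maximum average degree.
It does not.
A $d$-degenerate graph has maximum average degree less than $2d$, so the threshold for maximum average degree $\Delta$ is at most $(1.704+o(1))/\Delta$, well below $e/\Delta$.
For small degrees, taking $d=2$ and $M=11$ gives $\lambda_2<0.749$, whereas $\lambda_c(4)=27/16$.

\begin{corollary}
Unless $\NP=\RP$, there is no FPRAS for the number of independent sets in $2$-degenerate graphs.
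\end{corollary}

The lower bound in Theorem~\ref{thm:location} is not special to the hard-core model.
Let $A$ be a symmetric nonnegative matrix and $b$ a nonnegative vector, both indexed by the spins $\{0,\dots,q-1\}$, with $A_{00}>0$ and $b_0=1$. Put
\[
  Z_{A,b}(G):=\sum_{\sigma:V\to\{0,\dots,q-1\}}\ \prod_{uv\in E}A_{\sigma_u\sigma_v}\prod_{v\in V}b_{\sigma_v}.
\]
Pinning a neighbour to spin $j$ multiplies the activity of spin $i$ by $A_{ij}/A_{0j}$.
Guo and Zhang \cite{GZ26} predicted a transition on planar graphs for all spin systems whose parameter regime is preserved by pinning.
We prove the tractable side of this prediction for the regime of small activities, with any number of spins and on all sparse graphs.
Say that a graph is \emph{$d$-orientable} if its edges can be oriented with all out-degrees at most $d$.
Graphs of degeneracy or arboricity at most $d$ are $d$-orientable.

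\begin{theorem}\label{thm:general}
Let $d\ge1$. Suppose that $A_{ij}\le A_{0j}$ for all $i,j$, and that $\sum_{i\ne0}b_i\le\frac1{16d}$.
Then Glauber dynamics has spectral gap at least $\frac1{10n}$ on every $n$-vertex $d$-orientable graph, and $Z_{A,b}$ has an FPRAS on these graphs.
\end{theorem}

Planar graphs are $3$-orientable, so this includes the hard-core and antiferromagnetic algorithms of \cite{GZ26}.

Three questions are left open.
The class of planar graphs is not extensible, so our hardness proof does not give a sharp threshold for it, although it does for unions of two planar graphs.
We do not treat $\lambda=\lambda_*$, and the exponent of our running time grows as $\lambda$ approaches $\lambda_*$.
Finally, we have no closed form for $\lambda_d$.

\subsection{Technical overview}

For bounded degree, the algorithm and the reduction meet because both can be analysed on the regular tree.
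We know of no extremal object for sparse graphs.
Instead, we show that any obstruction to the algorithm can be turned into a hardness gadget.

Below $\lambda_*$ the susceptibility is bounded by definition.
We then follow the local-to-global argument \cite{AL20,ALO24,CE22}, which pins one vertex at a time.
A bound on $\chi$ is useful only at vertices whose marginals are not small, so we always pin a vertex of low degree in the remaining graph.
By sparsity, half of the remaining vertices qualify.

Above $\lambda_*$ we have one finite graph $H$, of unknown structure, whose susceptibility at a smaller activity is large.
We take many copies of $H$ and spend the spare activity on a weak ferromagnetic interaction between every two of them.
This needs only vertices of degree at most two.
The key step, Lemma~\ref{lem:coexistence}, uses Brouwer's theorem to show that the resulting system has coexisting phases for some choice of fields.
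We then reduce from maximum cut, as in \cite{Sly10,SS14}.
Mean-field gadgets built from single Ising spins were used in \cite{GKK24,GSV26}.
In contrast to these works, we know neither the number of phases nor their shape, and the reduction has to work regardless.

Theorem~\ref{thm:general} uses the Bochner method, which bounds the square of the generator from below \cite{BCDP06,KKO13}.
Recent applications include \cite{GJMPPS26,GZ26,CL26}.
Our addition is to treat all in-neighbours of a vertex as one term, and to control that term by a matching \emph{upper} bound on the square.
The two bounds are proved in one induction, in which in-degrees never appear.

For the upper bound in Theorem~\ref{thm:location}, we use random lifts of a graph with geometrically growing layers.
Their free energy is given by the Bethe approximation \cite{Ruo12,Von13}, and we show that it is singular.

\section{FPRAS on sparse graphs}

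\subsection{Markov chain preliminaries}

Let $\mu$ be a distribution on spin configurations of an $n$-vertex set $V$.
A step of Glauber dynamics picks a uniformly random vertex and resamples its spin given the others.
For $U\subseteq V$, write
\[
  \cV_U(f):=\Ex_\mu\left[\Var_\mu(f\mid\sigma_{V\setminus U})\right],
\]
and abbreviate $\cV_{\{v\}}$ to $\cV_v$.
The transition operator is an average of orthogonal projections in $L^2(\mu)$, so its spectrum is nonnegative. Its spectral gap is
\[
  \gap(\mu)=\inf_{f:\,\Var_\mu f>0}\frac{\sum_{v}\cV_v(f)}{n\Var_\mu f}.
\]
From any start, the chain is within total variation distance $\eps$ of $\mu$ after $O\big(\gap(\mu)^{-1}\log\frac1{\eps\mu_{\min}}\big)$ steps, where $\mu_{\min}$ is the least positive probability \cite{LP17}.
For a fixed spin system on graphs with $O(n)$ edges, $\log\mu_{\min}^{-1}=O(n)$.

In all our systems, each vertex has spin $0$ with probability bounded away from zero under every pinning.
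The probability of the all-zero configuration is a product of $n$ such conditional probabilities.
Hence an inverse polynomial gap, valid after pinning any set of vertices to $0$, yields an FPRAS \cite{JVV86}.
As usual, fixed real parameters of an algorithm are assumed to be efficiently computable.

\subsection{From susceptibility to the spectral gap}

\begin{lemma}\label{lem:local-global}
Fix $\lambda,K,\bar d>0$.
Suppose that every induced subgraph $G'$ of an $n$-vertex graph $G$ has average degree at most $\bar d$ and satisfies $\chi(G',\lambda)\le K$.
Then $\gap(\mu_{G,\lambda})\ge c\,n^{-C-1}$, where $c,C>0$ depend only on $\lambda$, $K$ and $\bar d$.
\end{lemma}

\begin{proof}
Let $\beta:=\lambda(1+\lambda)^{-2\bar d-2}$ and $C:=\lceil 2K/\beta\rceil$, and fix a function $f$.
We claim that every nonempty $U\subseteq V$ contains a vertex $v$ with
\begin{align}\label{eq:one-step}
  \cV_{U\setminus\{v\}}(f)\ge\left(1-\frac C{|U|}\right)\cV_U(f).
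\end{align}
Let $T$ be the set of vertices of degree at most $2\bar d$ in $G[U]$, so that $|T|\ge|U|/2$.
Condition on $\sigma_{V\setminus U}$, and let $U'\subseteq U$ be the set of vertices with no occupied neighbour outside $U$.
The conditional law $\nu$ is the hard-core model on $G[U']$, with $U\setminus U'$ unoccupied.

Put $a_v:=\Cov_\nu(f,\sigma_v)$ for $v\in U'$. Then
\[
  \norm{a}_2^2=\Cov_\nu(f,\inner{a,\sigma})\le\sqrt{K\Var_\nu f}\,\norm{a}_2,
\]
so $\norm a_2^2\le K\Var_\nu f$.
Under any pinning, a vertex is unoccupied with probability at least $1/(1+\lambda)$.
Thus $v\in T\cap U'$ is occupied with probability at least $\lambda(1+\lambda)^{-2\bar d-1}$, and $\Var_\nu\sigma_v\ge\beta$.
Since $\sigma_v$ is binary,
\[
  \sum_{v\in T}\Var_\nu\big(\Ex_\nu[f\mid\sigma_v]\big)
  =\sum_{v\in T\cap U'}\frac{a_v^2}{\Var_\nu\sigma_v}\le\frac K\beta\Var_\nu f.
\]
Averaging over $\sigma_{V\setminus U}$ and using the law of total variance gives
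\[
  \sum_{v\in T}\big(\cV_U(f)-\cV_{U\setminus\{v\}}(f)\big)\le\frac K\beta\,\cV_U(f).
\]
The vertex with the smallest term satisfies \eqref{eq:one-step}.

Start from $U=V$ and apply \eqref{eq:one-step} until $|U|\le C$.
The final set satisfies
\[
  \cV_U(f)\ge\prod_{j=C+1}^n\left(1-\frac Cj\right)\Var_\mu f\ge n^{-C}\Var_\mu f.
\]
There are finitely many graphs on at most $C$ vertices, and Glauber dynamics is irreducible on each.
Hence $\sum_{v\in U}\cV_v(f)\ge c\,\cV_U(f)$ for some $c=c(\lambda,C)>0$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Item \eqref{item:easy} of Theorem~\ref{thm:main}]
If $\lambda<\lambda_*$, then \eqref{eq:threshold} gives
\begin{align}\label{eq:chi-bound}
  \chi(G,\lambda)\le\frac1{\log(\lambda_*/\lambda)}\qquad\text{for all }G\in\cG.
\end{align}
Lemma~\ref{lem:local-global} now gives polynomial mixing.
Pinning a vertex to $0$ deletes it, and the graph stays in $\cG$, so we also obtain an FPRAS.
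\end{proof}

\subsection{General spin systems with small activities}

Let $\mu$ be a Gibbs distribution on $G$, that is, a normalised product of nonnegative vertex and edge weights.
Write $\sigma^{v\to i}$ for $\sigma$ with the spin at $v$ replaced by $i$.
We call $\mu$ \emph{$\lambda$-dilute} if
\begin{align}\label{eq:dilute}
  \sum_{i\ne0}\mu(\sigma^{v\to i})\le\lambda\,\mu(\sigma^{v\to0})\qquad\text{for all $\sigma$ and $v$.}
\end{align}
The support of such a distribution is closed under changing spins to $0$.
So we may define commuting operators on $L^2(\mu)$ by
\[
  D_vf(\sigma):=f(\sigma)-f(\sigma^{v\to0}).
\]
In this subsection, norms and inner products of functions are those of $L^2(\mu)$.

\begin{lemma}\label{lem:bochner}
Let $\mu$ be a $\lambda$-dilute Gibbs distribution on a $d$-orientable graph.
Put $\eta:=5\sqrt{\lambda d/2}$ in general, and $\eta:=\sqrt{8\lambda d}$ for the hard-core model.
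If $\eta<1$, then every $f$ satisfies
\[
  (1-\eta)\Var_\mu f\le\sum_{v\in V}\norm{D_vf}^2.
\]
\end{lemma}

\begin{proof}
Let $L_v:=D_v^*D_v$, and let $L_S:=\sum_{v\in S}L_v$ for $S\subseteq V$.
Computing the adjoint gives $L_vf=D_vf+B_vf$, where
\[
  B_vf(\sigma):=-\mathbf 1\{\sigma_v=0\}\sum_{i\ne0}\frac{\mu(\sigma^{v\to i})}{\mu(\sigma)}\,D_vf(\sigma^{v\to i}).
\]
The functions $D_vf$ and $B_vf$ have disjoint supports. Together with Cauchy--Schwarz and \eqref{eq:dilute}, this gives
\begin{align}\label{eq:B-small}
  \norm{D_vf}\le\norm{L_vf},\qquad\norm{B_vf}\le\sqrt\lambda\,\norm{D_vf}.
\end{align}

We first compute the cross terms.
If $u\ne v$ are not adjacent, their spins are independent given all the others.
Then $D_u,D_u^*$ commute with $D_v,D_v^*$, so
\begin{align}\label{eq:nonadjacent}
  \inner{L_vf,L_uf}=\norm{D_uD_vf}^2.
\end{align}
For arbitrary $u\neq v$ we have $\inner{L_vf,L_uf}=\inner{B_vf,L_uf}+\inner{D_uD_vf,D_uf}$.
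The function $D_uD_vf$ vanishes unless $\sigma_v\ne0$. On that event $D_uf=D_uD_vf+h$, where
\[
  h(\sigma):=\mathbf 1\{\sigma_v\ne0\}\,D_uf(\sigma^{v\to0}).
\]
By \eqref{eq:dilute}, $\norm h^2\le\lambda\norm{D_uf}^2$. Therefore
\begin{align}\label{eq:adjacent}
  \inner{L_vf,L_uf}=\norm{D_uD_vf}^2+\inner{B_vf,L_uf}+\xi_{uv},
  \qquad|\xi_{uv}|\le\sqrt\lambda\,\norm{D_uD_vf}\norm{D_uf}.
\end{align}
In the hard-core model, $D_uD_vf=0$ for adjacent $u$ and $v$, so $\xi_{uv}=0$ on edges.

For $S\subseteq V$, define
\[
  \cE(S):=\sum_{v\in S}\norm{L_vf}^2,\qquad
  \cR(S):=\sum_{(u,v)\in S^2,\ u\ne v}\norm{D_uD_vf}^2,\qquad
  \cQ(S):=\cE(S)+\cR(S).
\]
We prove by induction on $|S|$ that
\begin{align}\label{eq:two-sided}
  (1-\eta)\,\cQ(S)\le\norm{L_Sf}^2\le(1+\eta)\,\cQ(S).
\end{align}
The case $S=\emptyset$ is trivial.
Fix an orientation with out-degrees at most $d$, and for $v\in S$ let $S_v:=\{u\in S:u\to v\}$.
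By \eqref{eq:nonadjacent} and \eqref{eq:adjacent},
\begin{align}\label{eq:expansion}
  \norm{L_Sf}^2-\cQ(S)=2\sum_{v\in S}\inner{B_vf,L_{S_v}f}+2\sum_{v\in S}\sum_{u\in S_v}\xi_{uv}.
\end{align}
Each vertex, and hence each pair of vertices, lies in at most $d$ of the sets $S_v$.
Thus $\sum_{v\in S}\cQ(S_v)\le d\,\cQ(S)$.
As $v\notin S_v$, the induction hypothesis applies to $S_v$ and gives $\norm{L_{S_v}f}^2\le2\cQ(S_v)$.
By \eqref{eq:B-small} and Cauchy--Schwarz, the first term on the right of \eqref{eq:expansion} has absolute value at most
\[
  2\sqrt{\lambda\,\cE(S)}\sqrt{2d\,\cQ(S)}\le\sqrt{8\lambda d}\;\cQ(S).
\]
The second term is zero for the hard-core model. In general its absolute value is at most
\[
  2\sqrt\lambda\,\sqrt{\cR(S)/2}\,\sqrt{d\,\cE(S)}\le\sqrt{\lambda d/2}\;\cQ(S).
\]
Adding the two bounds proves \eqref{eq:two-sided}.

Taking $S=V$ and using \eqref{eq:B-small}, we get $\norm{L_Vf}^2\ge(1-\eta)\inner{f,L_Vf}$ for all $f$.
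So each nonzero eigenvalue of the positive semidefinite operator $L_V$ is at least $1-\eta$.
A function in its kernel is unchanged by setting spins to $0$, and is therefore constant.
Since $\inner{f,L_Vf}=\sum_v\norm{D_vf}^2$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Since $A_{ij}\le A_{0j}$, the Gibbs distribution is $\lambda$-dilute with $\lambda=\frac1{16d}$.
This remains true after pinning vertices to $0$.
Let $(p_i)$ be the conditional law of $\sigma_v$ given the other spins, and let $(f_i)$ be the corresponding values of $f$.
Then $p_0\ge1/(1+\lambda)$, and the conditional variance is
\[
  \sum_{i<j}p_ip_j(f_i-f_j)^2\ge p_0\sum_ip_i(f_i-f_0)^2.
\]
Hence $\cV_v(f)\ge\norm{D_vf}^2/(1+\lambda)$.
By Lemma~\ref{lem:bochner},
\[
  n\gap(\mu)\ge\frac{1-5/\sqrt{32}}{1+1/16}>\frac1{10}.\qedhere
\]
\end{proof}

\section{NP-hardness above the threshold}

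This section proves Item \eqref{item:hard} of Theorem~\ref{thm:main}.
The class $\cG$ is extensible throughout, and sparsity is not needed.

\subsection{Two gadgets}

The first gadget lowers the activity of a vertex.

\begin{lemma}\label{lem:fields}
Let $G\in\cG$, let $w_v\in(0,\lambda]$ for $v\in V(G)$, and let $\eps>0$.
One can attach pendant trees to $G$ to obtain $G'\in\cG$ with the following property.
Give every vertex of $G'$ activity $\lambda$ and sum out the new vertices.
Up to a constant factor, the result is the hard-core model on $G$ with activities $w'_v$ satisfying $|\log(w_v'/w_v)|\le\eps$.

Consequently, if $\chi(G,\lambda)\le K$ for all $G\in\cG$, then the same bound holds on $\cG$ with arbitrary activities in $(0,\lambda]$.
\end{lemma}

\begin{proof}
Join $v$ to the centre of a new star with $j$ leaves.
The star contributes $(1+\lambda)^j$ if $v$ is occupied and $(1+\lambda)^j+\lambda$ otherwise.
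So it multiplies the activity of $v$ by $e^{-\delta}$, where $\delta:=\log(1+\lambda(1+\lambda)^{-j})$.
Choose $j$ with $\delta\le\eps$, and attach $\lfloor\delta^{-1}\log(\lambda/w_v)\rfloor$ stars to each $v$.

The covariance matrix for the activities $w'$ is a principal submatrix of that of $\mu_{G',\lambda}$.
Letting $\eps\to0$ gives the last claim.
\end{proof}

The second gadget creates a mean-field interaction.
For $H\in\cG$, take $N$ disjoint copies of $H$, and write $v_1,\dots,v_N$ for the copies of a vertex $v$.
For every $v$ and every $i<j$, add a \emph{connector} adjacent to $v_i$ and $v_j$.
The resulting graph $H^{(N)}$ lies in $\cG$.
Given independent sets in the $N$ copies, let $m_v$ be the fraction of $v_1,\dots,v_N$ that are occupied.

\begin{lemma}\label{lem:mean-field}
Let $g_v\in\mathbb R$ and $J_v>0$ for $v\in V(H)$.
Give each copy of $v$ activity $\exp\big(g_v+J_v(1-\frac1{2N})\big)$, and give each of their connectors activity $e^{J_v/N}-1$.
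After summing out the connectors, the weight of a tuple in $\cI(H)^N$ is proportional to
\begin{align}\label{eq:mean-field}
  \exp\Big(N\sum_{v\in V(H)}\big(g_vm_v+\tfrac12J_vm_v^2\big)\Big).
\end{align}
\end{lemma}

\begin{proof}
A connector contributes $e^{J_v/N}$ if both of its neighbours are unoccupied, and $1$ otherwise.
The logarithm of the total contribution for $v$ is
\[
  \frac{J_v}N\binom{N(1-m_v)}2=\frac{J_v(N-1)}2-J_v\left(N-\frac12\right)m_v+\frac{NJ_vm_v^2}2.
\]
The activities of the copies cancel the linear term and leave $Ng_vm_v$.
\end{proof}

\subsection{Phase coexistence}

For a distribution $\nu$ on $\cI(H)$, let $\Ent(\nu)$ be its Shannon entropy and $m(\nu)\in[0,1]^{V(H)}$ its vector of marginals.
When every $J_v$ equals $J$, the weights \eqref{eq:mean-field} are governed for large $N$ by the maximisers of
\[
  \Phi_g(\nu):=\Ent(\nu)+\inner{g,m(\nu)}+\frac J2\norm{m(\nu)}_2^2.
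\]

\begin{lemma}\label{lem:coexistence}
Let $x>0$ and $J>1/\chi(H,x)$.
There is $g\in[\log x-J,\log x]^{V(H)}$ such that $\Phi_g$ has two maximisers with different marginal vectors.
\end{lemma}

\begin{proof}
Suppose that, for each $g$ in this box, all maximisers share one marginal vector $m^*(g)$.
As $\Phi$ is jointly continuous and $\nu$ ranges over a compact set, $m^*$ is continuous.
The map $g\mapsto(\log x)\mathbf 1-Jm^*(g)$ sends the box to itself.
By Brouwer's theorem it has a fixed point $g$. With $m^*:=m^*(g)$, we have $g+Jm^*=(\log x)\mathbf 1$.

Let $\mu:=\mu_{H,x}$. Completing the square around $m^*$ gives, for every $\nu$,
\begin{align}\label{eq:square}
  \Phi_g(\nu)=\Phi^\circ-\KL(\nu\,\|\,\mu)+\frac J2\norm{m(\nu)-m^*}_2^2,
  \qquad\Phi^\circ:=\log Z(H,x)-\frac J2\norm{m^*}_2^2,
\end{align}
where $\KL$ is relative entropy.
A maximiser has marginal vector $m^*$, so $\max\Phi_g\le\Phi^\circ$.
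Putting $\nu=\mu$ in \eqref{eq:square} then forces $m(\mu)=m^*$.

Let $a$ be a unit eigenvector of the covariance matrix of $\mu$ with eigenvalue $\chi:=\chi(H,x)$, and let $\nu_s(\sigma)\propto\mu(\sigma)e^{s\inner{a,\sigma}}$.
As $s\to0$,
\[
  \KL(\nu_s\,\|\,\mu)=\tfrac12\chi s^2+O(s^3),\qquad m(\nu_s)=m^*+s\chi a+O(s^2).
\]
So $\Phi_g(\nu_s)=\Phi^\circ+\frac12\chi(J\chi-1)s^2+O(s^3)$.
This exceeds $\Phi^\circ$ for small $s\neq0$, a contradiction.
\end{proof}

For the rest of this section, fix $\lambda>\lambda_*(\cG)$.
By \eqref{eq:threshold}, there are $H\in\cG$, $x>0$ and $J$ with
\[
  1/\chi(H,x)<J<\log(\lambda/x).
\]
Fix $g$ as in Lemma~\ref{lem:coexistence}. Then
\begin{align}\label{eq:slack}
  g_v+J<\log\lambda\qquad\text{for all }v\in V(H).
\end{align}
Fix a vertex $r$ whose marginal is not the same for all maximisers of $\Phi_g$.
Let $t_-<t_+$ be the least and greatest values of $m_r(\nu)$ over the maximisers.

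Let $W_N$ be the sum of \eqref{eq:mean-field} over $\cI(H)^N$, with this $g$ and all $J_v=J$.
Let $\pi_N$ be the law of $m_r$ under the normalised weights.
By Stirling's formula, the tuples with a given empirical distribution $\nu$ have total weight $\exp(N\Phi_g(\nu)+O(\log N))$.
There are $N^{O(1)}$ empirical distributions.
Every distribution is within $O(1/N)$ of one of them, and this rounding changes $\Phi_g$ by $O(\frac{\log N}N)$.
Hence
\begin{align}\label{eq:laplace}
  \log W_N=N\max\Phi_g+O(\log N),
\end{align}
and $\pi_N$ has the following two properties.
\begin{enumerate}
  \item[(P1)] Within $O(1/N)$ of each of $t_-$ and $t_+$ there is a point $t$ with $\pi_N(t)\ge N^{-O(1)}$.
  \item[(P2)] For every $\delta>0$ there is $c_\delta>0$ such that, for large $N$, $\pi_N(t)\le e^{-c_\delta N}$ whenever $t$ is at distance at least $\delta$ from $[t_-,t_+]$.
\end{enumerate}
For (P2), note that the distributions with such a value of $m_r$ form a compact set containing no maximiser.

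\begin{lemma}\label{lem:diverges}
For $\lambda>\lambda_*(\cG)$, we have $\sup_{G\in\cG}\chi(G,\lambda)=\infty$.
\end{lemma}

\begin{proof}
Suppose that the supremum is $K<\infty$.
Let $P_N(s)$ be $\frac1N\log W_N$ with $g_r$ replaced by $g_r+s$.
By \eqref{eq:slack}, the activities in Lemma~\ref{lem:mean-field} are at most $\lambda$ for all large $N$ and all $s$ in a fixed neighbourhood of $0$.
There, Lemma~\ref{lem:fields} gives $P_N''(s)=\frac1N\Var(Nm_r)\le K$.
As in \eqref{eq:laplace}, $P_N(s)$ tends to $P(s):=\max_\nu\{\Phi_g(\nu)+s\,m_r(\nu)\}$.
Thus, for all small $s>0$,
\[
  s(t_+-t_-)\le P(s)+P(-s)-2P(0)\le Ks^2,
\]
which is impossible.
\end{proof}

\subsection{Reduction from maximum cut}

\begin{proposition}[\cite{AK00,BK99}]\label{prop:maxcut}
There is $\eps_0>0$ such that it is \NP{}-hard to approximate the maximum cut size of an $n$-vertex cubic graph within additive error $\eps_0n$.
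\end{proposition}

The gadget may have further phases between $t_-$ and $t_+$. We suppress them with a convex potential.
Define
\[
  \psi(s):=\log\big(1+\lambda(2-s)\big),\qquad
  \varphi(t):=2\lambda^2t^2+\alpha t,\qquad
  \theta(s,t):=\psi(s+t)+\frac{\varphi(s)+\varphi(t)}3,
\]
where $\alpha$ is chosen so that $\theta(t_-,t_-)=\theta(t_+,t_+)$. Call this common value $\theta_0$.
Since $\psi$ is strictly concave,
\[
  \gamma:=\theta(t_-,t_+)-\theta_0=\psi(t_-+t_+)-\frac{\psi(2t_-)+\psi(2t_+)}2>0.
\]
For a cubic graph $F$ on $[n]$ and $t\in[0,1]^n$, let
\[
  \Psi(t):=\sum_{ij\in E(F)}\theta(t_i,t_j)=\sum_{i}\varphi(t_i)+\sum_{ij\in E(F)}\psi(t_i+t_j).
\]
We have $\varphi''=4\lambda^2$, and $\psi''\ge-\lambda^2$ on $[0,2]$. So $\Psi$ is convex in each coordinate separately.
If $t_i=(1-y_i)t_-+y_it_+$ with $y\in[0,1]^n$, then Jensen's inequality in each coordinate gives
\begin{align}\label{eq:rounding}
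  \Psi(t)\le\frac{3n}2\theta_0+\gamma\sum_{ij\in E(F)}(y_i+y_j-2y_iy_j)
  \le\frac{3n}2\theta_0+\gamma\maxcut(F)=:\Psi^*.
\end{align}
The second inequality holds because the sum is the expected size of a random cut.
Both are equalities when $y$ is the indicator of a maximum cut.

We now build the instance. Let $N$ be large and $k:=\lfloor\sqrt N\rfloor$.
In Lemma~\ref{lem:mean-field}, use $g_v$ and $J$ at every $v\ne r$, and use $g_r+\alpha k/N$ and $J+4\lambda^2k/N$ at $r$.
This change at $r$ multiplies \eqref{eq:mean-field} by $e^{k\varphi(m_r)}$.
By \eqref{eq:slack}, all activities are at most $\lambda$ for large $N$.
Implement them by Lemma~\ref{lem:fields} with $\eps=1/|V(H^{(N)})|$, so that each weight is correct within a factor of $e$, up to a common constant.
Call the resulting graph $\Gamma_N$. It does not depend on $F$.

Take one copy of $\Gamma_N$ for each vertex of $F$.
For each edge $ij$ of $F$, add $k$ paths of length three, each joining a copy of $r$ in gadget $i$ to a copy of $r$ in gadget $j$.
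Use every copy of $r$ at most once, which is possible as $3k\le N$.
Each path is made by adding a vertex of degree one and then a vertex of degree two, so the resulting graph $G_F$ lies in $\cG$.

For $t\in\{0,\frac1N,\dots,1\}^n$, let $Z(t)$ be the contribution to $Z(G_F,\lambda)$ of the independent sets that occupy a fraction $t_i$ of the copies of $r$ in gadget $i$, for every $i$.
Below, all error terms are uniform in $F$ and $t$, and $o(\cdot)$ refers to $N\to\infty$.

\begin{lemma}\label{lem:weights}
There is $C_N>0$, independent of $F$ and $t$, such that
\[
  Z(t)=C_N^{\,n}\,e^{k\Psi(t)+O(n)}\prod_{i=1}^n\pi_N(t_i),
\]
where the implicit constant does not depend on $N$.
\end{lemma}

\begin{proof}
The interior of a path with endpoints $u,v$ contributes $1+\lambda(2-\sigma_u-\sigma_v)$.
Sum out these interiors, the pendant trees and the connectors.
The weights \eqref{eq:mean-field} are symmetric in the $N$ copies of $H$, so
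\[
  Z(t)=C_N^{\,n}\,e^{O(n)}\prod_{i}\pi_N(t_i)e^{k\varphi(t_i)}\cdot
  \Ex\Big[\prod_{\text{paths }uv}\big(1+\lambda(2-\sigma_u-\sigma_v)\big)\Big].
\]
In the expectation, the occupied copies of $r$ in gadget $i$ form a uniformly random subset of size $Nt_i$, independently for each $i$.

Reveal the endpoints one path at a time.
At most $3k$ vertices of each gadget are ever revealed.
Given any history, the next endpoint in gadget $i$ is therefore occupied with probability $t_i+O(k/N)$.
So the factor of a path between gadgets $i$ and $j$ has conditional expectation $\exp(\psi(t_i+t_j)+O(k/N))$.
There are $3nk/2$ paths, and the errors sum to $O(nk^2/N)=O(n)$.
\end{proof}

\begin{proof}[Proof of Item \eqref{item:hard} of Theorem~\ref{thm:main}]
The statement about $\chi$ is Lemma~\ref{lem:diverges}.

Let $\bar t_i$ be the point of $[t_-,t_+]$ nearest to $t_i$.
The function $\Psi$ is $L$-Lipschitz in each coordinate, for a constant $L$.
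Fix $\delta>0$. The quantity $\pi_N(t_i)e^{kL|t_i-\bar t_i|}$ is at most $e^{kL\delta}$ if $|t_i-\bar t_i|<\delta$.
Otherwise it is at most $1$ for large $N$, by (P2) and $k=o(N)$.
As $\delta$ is arbitrary, Lemma~\ref{lem:weights} gives
\begin{align}\label{eq:upper}
  Z(t)\le C_N^{\,n}\exp\big(k\Psi(\bar t)+o(kn)\big).
\end{align}
Conversely, let $s\in\{t_-,t_+\}^n$. By (P1) and $\log N=o(k)$, there is $t$ with $\norm{t-s}_\infty=O(1/N)$ and
\begin{align}\label{eq:lower}
  Z(t)\ge C_N^{\,n}\exp\big(k\Psi(s)-o(kn)\big).
\end{align}
There are $(N+1)^n=e^{o(kn)}$ vectors $t$. With \eqref{eq:rounding}, we conclude that
\begin{align}\label{eq:total}
  \log Z(G_F,\lambda)=n\Big(\log C_N+\frac32k\theta_0\Big)+k\gamma\maxcut(F)+o(kn).
\end{align}

Fix $N$ so large that the error in \eqref{eq:total} is at most $\eps_0\gamma kn/3$.
Now $\Gamma_N$ is a fixed graph, so $G_F$ has $O(n)$ vertices and can be built in polynomial time.
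For small $c>0$, an estimate of $Z(G_F,\lambda)$ within a factor $e^{c|V(G_F)|}$ gives the left side of \eqref{eq:total} within $\eps_0\gamma kn/3$.
Using fixed rational approximations of the constants in \eqref{eq:total}, we obtain $\maxcut(F)$ within $\eps_0n$.
This is \NP{}-hard by Proposition~\ref{prop:maxcut}.

For slow mixing, let $F$ range over a family of cubic bipartite expanders, with Laplacian spectral gap at least $\kappa\in(0,3]$.
Then $\maxcut(F)=3n/2$.
Given $t$, write $\bar t_i=(1-y_i)t_-+y_it_+$.
Put $z_i:=y_i$ on one side of $F$ and $z_i:=1-y_i$ on the other, and let $\bar z$ be the average of the $z_i$.
By \eqref{eq:rounding},
\begin{align*}
  \frac{\Psi^*-\Psi(\bar t)}{\gamma}
  &\ge\sum_{ij\in E(F)}(z_i+z_j-2z_iz_j)
  =\sum_{ij\in E(F)}(z_i-z_j)^2+3\sum_iz_i(1-z_i)\\
  &\ge\kappa\sum_i\big((z_i-\bar z)^2+z_i(1-z_i)\big)=\kappa n\,\bar z(1-\bar z).
\end{align*}
By \eqref{eq:upper} and \eqref{eq:total}, the event $\bar z\in[\frac13,\frac23]$ has probability at most $\exp(-\frac29\kappa\gamma kn+o(kn))$.
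By \eqref{eq:lower} and \eqref{eq:total}, each of the events $\bar z<\frac13$ and $\bar z>\frac23$ has probability at least $e^{-o(kn)}$.
One step of Glauber dynamics changes $\bar z$ by at most $1/n$.
For a large fixed $N$, the conductance is thus $e^{-\Omega(n)}$, and the mixing time is $e^{\Omega(n)}$ \cite{LP17}.
\end{proof}

\section{Location of the threshold}

We begin with the lower bound.

\begin{lemma}\label{lem:positive}
If $\cG$ is extensible and its members are $d$-orientable, then $\lambda_*(\cG)\ge\frac1{8d}$.
\end{lemma}

\begin{proof}
Let $\lambda<\frac1{8d}$. For $f=\inner{a,\sigma}$ we have $D_vf=a_v\sigma_v$.
So Lemma~\ref{lem:bochner} gives $\chi(G,\lambda)\le(1-\sqrt{8\lambda d})^{-1}$ for all $G\in\cG$.
By Lemma~\ref{lem:diverges}, $\lambda\le\lambda_*(\cG)$.
\end{proof}

A graph whose subgraphs all have average degree at most $2d$ is $d$-orientable \cite{Hak65}.
Hence $\lambda_*(\cG)>0$ for every sparse extensible class.
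Taking $H$ to be a single vertex in \eqref{eq:threshold} shows that $\lambda_*(\cG)<\infty$.
This completes the proof of Theorem~\ref{thm:main}.

For the upper bound, let $H$ be a graph without isolated vertices.
On the polytope of vectors $m\ge0$ with $m_u+m_v\le1$ for all edges $uv$, define the Bethe entropy
\begin{align*}
  S(m):={}&\sum_v\big(-m_v\log m_v+(\deg v-1)(1-m_v)\log(1-m_v)\big)\\
  &-\sum_{uv\in E(H)}(1-m_u-m_v)\log(1-m_u-m_v).
\end{align*}
Let $B_H(h):=\max_m\{S(m)+\inner{h,m}\}$, and write $Z(H,e^h)$ for the partition function with activities $e^{h_v}$.

\begin{proposition}[{\cite[Section 4]{Ruo12}}]\label{prop:ruozzi}
If $H$ is bipartite, then $\log Z(H,e^h)\ge B_H(h)$ for all $h\in\mathbb R^{V(H)}$.
\end{proposition}

Ruozzi proves this bound for every binary model with log-supermodular factors.
The hard-core model on a bipartite graph takes that form when the spins on one side are flipped.

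\begin{lemma}\label{lem:bethe-smooth}
Let $H$ be bipartite and $d$-degenerate, and let $\lambda<\lambda_d$.
On $\mathcal U:=(-\infty,\log\lambda)^{V(H)}$, the maximiser $m(h)$ in the definition of $B_H(h)$ is unique, is a Lipschitz function of $h$, and satisfies $m_v(h)\le e^{h_v}$.
\end{lemma}

\begin{proof}
Form a random lift $\widetilde H_N$ by replacing each vertex of $H$ with $N$ vertices, and each edge with an independent uniformly random perfect matching.
Vertices inherit their activities from $H$.
Every lift is bipartite and $d$-degenerate.
Applying Proposition~\ref{prop:ruozzi} to the lift, with a maximiser for $H$ as a test vector, gives $\log Z(\widetilde H_N,e^h)\ge NB_H(h)$.
In the other direction, as in \cite{Von13}, Stirling's formula gives
\[
  \Ex Z(\widetilde H_N,e^h)
  =\sum_{(n_v)}\prod_v\binom N{n_v}e^{h_vn_v}\prod_{uv\in E(H)}\frac{\binom{N-n_u}{n_v}}{\binom N{n_v}}
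  =e^{NB_H(h)+O(\log N)}.
\]
By Jensen's inequality, $P_N(h):=\frac1N\Ex\log Z(\widetilde H_N,e^h)$ converges to $B_H(h)$.

By \eqref{eq:chi-bound} and Lemma~\ref{lem:fields}, we have $0\preceq\nabla^2P_N\preceq KI$ on $\mathcal U$, where $K:=1/\log(\lambda_d/\lambda)$.
Also $0\le\partial_vP_N\le e^{h_v}$, because a marginal is at most the corresponding activity.
The gradients are thus uniformly bounded and $K$-Lipschitz.
By Arzel\`a--Ascoli, $B_H$ is differentiable on $\mathcal U$, and its gradient has the same two properties.
Every maximiser is a subgradient of $B_H$ at $h$, and so equals $\nabla B_H(h)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:location}]
The lower bound is Lemma~\ref{lem:positive}.
For the upper bound, suppose for a contradiction that $p_0/(1-p_0)^{d+M}<\lambda<\lambda_d$.
The number $p_0$ is the smaller of the two distinct roots of
\[
  1-2\sqrt{dM}\,p+(d+M-1)p^2.
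\]
Choose $p_1\in(p_0,1)$ at which this quadratic is negative and $p_1/(1-p_1)^{d+M}<\lambda$.

Let $H$ have layers $V_0,\dots,V_\ell$ with $|V_i|=d^{\ell-i}M^i$.
Cover $V_i\cup V_{i+1}$ by disjoint copies of $K_{d,M}$, each with $d$ vertices in $V_i$ and $M$ in $V_{i+1}$.
Then $H$ is bipartite and $d$-degenerate, with degrees at most $d+M$.
Let $A_H$ and $D_H$ be its adjacency and degree matrices, and set
\[
  Y(p):=I+pA_H+p^2(D_H-I).
\]
The vector $z$ equal to $(-1)^i|V_i|^{-1/2}$ on $V_i$ has $\norm z_2^2=\ell+1$ and $z^{\mathsf T}A_Hz=-2\ell\sqrt{dM}$.
Fix $\ell$ so large that $z^{\mathsf T}Y(p_1)z<0$.
Since $Y(0)=I$, there is a least $p_2\in(0,p_1)$ at which $Y$ is singular.

For $0<p\le p_2$, put
\[
  m^p:=\frac p{1+p}\mathbf 1,\qquad h^p_v:=\log\frac p{(1-p)^{\deg v}}.
\]
Then $h^p\in\mathcal U$, and $m^p$ is interior to the polytope. From
\[
  \partial_vS(m)=-\log m_v-(\deg v-1)\log(1-m_v)+\sum_{u\sim v}\log(1-m_u-m_v)
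\]
we obtain
\begin{align}\label{eq:bethe-hessian}
  -\nabla S(m^p)=h^p,\qquad-\nabla^2S(m^p)=\frac{1+p}{p(1-p)}\,Y(p).
\end{align}
(This is the familiar form of the Bethe Hessian; see \cite{WF09}.)

We claim that $m(h^p)=m^p$ for all $p\in(0,p_2)$.
Near the origin, the diagonal terms $-1/m_v$ dominate $\nabla^2S$.
So there is a box $[0,\eps]^{V(H)}$ on whose interior $\nabla^2S$ is negative definite.
For small $p$, the stationary point $m^p$ is the unique maximiser of $S+\inner{h^p,\cdot}$ on this box.
The box also contains $m(h^p)$ by Lemma~\ref{lem:bethe-smooth}, so the claim holds for small $p$.

The set of $p\in(0,p_2)$ for which the claim holds is relatively closed, by continuity.
Suppose that it holds at $p$.
For $h$ near $h^p$, the point $m(h)$ is near $m^p$. It is therefore interior, and $-\nabla S(m(h))=h$.
As $Y(p)$ is invertible, $m(\cdot)$ agrees near $h^p$ with the local inverse of $-\nabla S$ at $m^p$.
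By \eqref{eq:bethe-hessian} the set is also open, and the claim follows.

The same argument shows that the Jacobian of $m(\cdot)$ at $h^p$ is $\frac{p(1-p)}{1+p}Y(p)^{-1}$.
Its norm tends to infinity as $p\uparrow p_2$, which contradicts the Lipschitz bound of Lemma~\ref{lem:bethe-smooth}.
This proves the upper bound.

If $d\to\infty$ and $M/d\to\rho^2$, then $d$ times the upper bound tends to $\frac1{2\rho}e^{(\rho+1/\rho)/2}$.
At $\rho=1+\sqrt2$ this equals $\frac12(\sqrt2-1)e^{\sqrt2}$.

It remains to show that $d\lambda_d$ converges.
Given a $d$-degenerate graph $G$, replace each vertex by $j$ nonadjacent twins. The new graph $G'$ is $jd$-degenerate.
Let $(1+y)^j=1+x$, and let $X_v$ be the number of occupied twins of $v$ under $\mu_{G',y}$.
The indicators $\tau_v:=\mathbf 1\{X_v>0\}$ have law $\mu_{G,x}$, and $\Ex[X_v\mid\tau]=\zeta\tau_v$ for a constant $\zeta\ge1$.
Hence $\Var\inner{a,X}\ge\Var\inner{a,\tau}$ for all $a$, and $\chi(G',y)\ge\chi(G,x)/j$.
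By Theorem~\ref{thm:main}, $x>\lambda_d$ implies $y\ge\lambda_{jd}$.

Thus $c_d:=d\log(1+\lambda_d)$ satisfies $c_{jd}\le c_d$.
For $d'\ge d$ and $j=\lfloor d'/d\rfloor$, we have $\lambda_{d'}\le\lambda_{jd}$, and so $c_{d'}\le\frac{d'}{jd}c_d$.
It follows that $\limsup_{d'}c_{d'}\le\inf_dc_d$, so $c_d$ converges.
Since $\lambda_d\to0$, the sequence $d\lambda_d$ has the same limit.
\end{proof}

\begin{thebibliography}{GJMPPS26}
\small
\bibitem[AJKPV24]{AJKPV24} N.~Anari, V.~Jain, F.~Koehler, H.~T. Pham, and T.-D. Vuong. Universality of spectral independence with applications to fast mixing in spin glasses. In \emph{SODA}, 2024.
\bibitem[AK00]{AK00} P.~Alimonti and V.~Kann. Some APX-completeness results for cubic graphs. \emph{Theoret. Comput. Sci.}, 237, 2000.
\bibitem[AL20]{AL20} V.~L. Alev and L.~C. Lau. Improved analysis of higher order random walks and applications. In \emph{STOC}, 2020.
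\bibitem[ALO24]{ALO24} N.~Anari, K.~Liu, and S.~Oveis Gharan. Spectral independence in high-dimensional expanders and applications to the hardcore model. \emph{SIAM J. Comput.}, 2024. arXiv:2001.00303.
\bibitem[BCDP06]{BCDP06} A.-S. Boudou, P.~Caputo, P.~Dai Pra, and G.~Posta. Spectral gap estimates for interacting particle systems via a Bochner-type identity. \emph{J. Funct. Anal.}, 232, 2006.
\bibitem[BK99]{BK99} P.~Berman and M.~Karpinski. On some tighter inapproximability results. In \emph{ICALP}, 1999.
\bibitem[CCCYZ25]{CCCYZ25} X.~Chen, Z.~Chen, Z.~Chen, Y.~Yin, and X.~Zhang. Rapid mixing on random regular graphs beyond uniqueness. arXiv:2504.03406, 2025.
\bibitem[CE22]{CE22} Y.~Chen and R.~Eldan. Localization schemes: a framework for proving mixing bounds for Markov chains. In \emph{FOCS}, 2022.
\bibitem[CL26]{CL26} X.~Chen and K.~Liu. A spectral local-to-global principle for spin systems on graphs with girth at least five. arXiv:2608.25491, 2026.
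\bibitem[CLY23]{CLY23} X.~Chen, J.~Liu, and Y.~Yin. Uniqueness and rapid mixing in the bipartite hardcore model. In \emph{FOCS}, 2023.
\bibitem[GJM15]{GJM15} L.~A. Goldberg, M.~Jerrum, and C.~McQuillan. Approximating the partition function of planar two-spin systems. \emph{J. Comput. System Sci.}, 81, 2015.
\bibitem[GJMPPS26]{GJMPPS26} A.~G\"obel, M.~Jenssen, M.~Michelen, M.~Pappik, W.~Perkins, and L.~Schiller. A simple proof of rapid mixing on random regular graphs beyond uniqueness. arXiv:2606.27545, 2026.
\bibitem[GKK24]{GKK24} A.~Galanis, A.~Kalavasis, and A.~V. Kandiros. On sampling from Ising models with spectral constraints. arXiv:2407.07645, 2024.
\bibitem[G\v{S}V16]{GSV16} A.~Galanis, D.~\v{S}tefankovi\v{c}, and E.~Vigoda. Inapproximability of the partition function for the antiferromagnetic Ising and hard-core models. \emph{Combin. Probab. Comput.}, 25, 2016.
\bibitem[G\v{S}V26]{GSV26} A.~Galanis, D.~\v{S}tefankovi\v{c}, and E.~Vigoda. Critical window for approximate counting in dense Ising models. arXiv:2603.21406, 2026.
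\bibitem[GZ26]{GZ26} H.~Guo and X.~Zhang. Approximating spin systems on planar graphs. arXiv:2608.06172, 2026.
\bibitem[Hak65]{Hak65} S.~L. Hakimi. On the degrees of the vertices of a directed graph. \emph{J. Franklin Inst.}, 279, 1965.
\bibitem[Hay06]{Hay06} T.~P. Hayes. A simple condition implying rapid mixing of single-site dynamics on spin systems. In \emph{FOCS}, 2006.
\bibitem[JVV86]{JVV86} M.~Jerrum, L.~G. Valiant, and V.~V. Vazirani. Random generation of combinatorial structures from a uniform distribution. \emph{Theoret. Comput. Sci.}, 43, 1986.
\bibitem[KKO13]{KKO13} Y.~Kondratiev, T.~Kuna, and N.~Ohlerich. Spectral gap for Glauber type dynamics for a special class of potentials. \emph{Electron. J. Probab.}, 18, 2013.
\bibitem[LL15]{LL15} J.~Liu and P.~Lu. FPTAS for \#BIS with degree bounds on one side. In \emph{STOC}, 2015.
\bibitem[LP17]{LP17} D.~A. Levin and Y.~Peres. \emph{Markov Chains and Mixing Times}. AMS, second edition, 2017.
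\bibitem[Ruo12]{Ruo12} N.~Ruozzi. The Bethe partition function of log-supermodular graphical models. In \emph{NIPS}, 2012. arXiv:1202.6035.
\bibitem[Sly10]{Sly10} A.~Sly. Computational transition at the uniqueness threshold. In \emph{FOCS}, 2010.
\bibitem[SS14]{SS14} A.~Sly and N.~Sun. Counting in two-spin models on $d$-regular graphs. \emph{Ann. Probab.}, 42, 2014.
\bibitem[SS\v{S}Y17]{SSSY17} A.~Sinclair, P.~Srivastava, D.~\v{S}tefankovi\v{c}, and Y.~Yin. Spatial mixing and the connective constant: optimal bounds. \emph{Probab. Theory Related Fields}, 168, 2017.
\bibitem[Von13]{Von13} P.~O. Vontobel. Counting in graph covers: a combinatorial characterization of the Bethe entropy function. \emph{IEEE Trans. Inform. Theory}, 59, 2013.
\bibitem[Wei06]{Wei06} D.~Weitz. Counting independent sets up to the tree threshold. In \emph{STOC}, 2006.
\bibitem[WF09]{WF09} Y.~Watanabe and K.~Fukumizu. Graph zeta function in the Bethe free energy and loopy belief propagation. In \emph{NIPS}, 2009.
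\end{thebibliography}

\end{document}
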